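\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title{Online bin packing of boxes in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In online $d$-dimensional box packing, axis-parallel boxes arrive one at a time and must be placed in unit cubes. The harmonic algorithm has asymptotic competitive ratio about $1.691^d$, which is optimal in bounded space. We give a deterministic algorithm with asymptotic competitive ratio $O(1.56^d)$. The base is smaller than the ratio of the best published online algorithm for one dimension. The algorithm cuts bins in about $\sqrt d$ stages and balances the demand for the resulting pieces. Its analysis uses entropy to reduce all possible bins of an optimal solution, in all dimensions, to a single one-dimensional inequality, which we prove without computer search.
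\end{abstract}

\section{Introduction}
Online bin packing is one of the oldest problems in the theory of online algorithms, and box packing is its standard geometric extension. An item is a box with sides $x=(x_1,\dots,x_d)\in(0,1]^d$, and a bin is a unit cube. Each item must receive a bin and a position before the next item is revealed. Items are placed parallel to the axes, without rotation, and the items of one bin must have disjoint interiors. The objective is to use few bins. Square and cube packing are the cases in which all sides of an item are equal.

For an input $I$, let $ALG(I)$ be the number of bins used by an algorithm $ALG$, and let $OPT(I)$ be the offline optimum. The \emph{asymptotic competitive ratio} of $ALG$ is the infimum of the numbers $R$ such that $ALG(I)\le R\cdot OPT(I)+C$ for all $I$. The constant $C$ may depend on $d$ but not on $I$.

A harmonic algorithm classifies items by their sides and devotes each bin to one class. Better algorithms let different classes share a bin. Epstein and Mualem~\cite{EM} carry this out for squares and cubes, and bound the weight of a bin by solving integer programs, separately for $d=2$ and $d=3$. For boxes, separating the classes costs a constant factor in \emph{every} coordinate, so much more is at stake. On the other hand, there are exponentially many classes, and the sides of an item may be correlated in an arbitrary way. In this work we show how to recover a large part of the loss in all coordinates at once.

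\subsection{Previous results}
For $d=1$, the algorithm Harmonic of Lee and Lee~\cite{LL} has a ratio approaching $T_\infty\approx1.69103$. The published bounds on the best ratio are $1.54278$ from below~\cite{BLB} and $1.57829$ from above~\cite{BUB}. A recent preprint lowers the latter to $1.57822$~\cite{Mar}.

For boxes, Coppersmith and Raghavan~\cite{CR} gave the first online algorithms, and Csirik and van Vliet~\cite{CV} obtained the ratio $T_\infty^d$. Epstein and van Stee~\cite{ES} achieved this ratio with a bounded number of open bins, and showed that it is optimal under that restriction. Better algorithms for rectangles were given by Seiden and van Stee~\cite{SS} and by Han et al.~\cite{Han}, who reached $2.5545$. For large $d$, these save a constant factor and leave the base $T_\infty$ unchanged. The published lower bounds for unrestricted algorithms that we know of are constants, such as $1.91$ for rectangles~\cite{Ep}. Offline, Caprara~\cite{Cap} obtained the asymptotic approximation ratio $T_\infty^{d-1}$, and Sharma~\cite{Sh} extended this to items that may be rotated.

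For squares and cubes, the algorithms of~\cite{EM} have ratios at most $2.0885$ and $2.5735$. For hypercubes, the best bounded space ratio is $\Theta(d/\log d)$~\cite{ES,KMW}.

\subsection{Our contribution}
\begin{itemize}
\item We give a deterministic online algorithm, Staged Harmonic, whose asymptotic competitive ratio is $O(1.56^d)$ (Theorem~\ref{main}). This is exponentially smaller than $T_\infty^d$, and also than the $d$-th power of the upper bounds above for one dimension.
\item We give a method of analysis that does not enumerate the bins of an optimal solution. We bound the entropy of a random item of such a bin in two ways, one that ignores the cuts of the algorithm and one that adapts to them. An average of the two bounds splits into one term per coordinate.
\item We show that the ratio of our algorithm is at least $1.5^d$, so the base in our analysis is within $4\%$ of its true value.
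\end{itemize}
We do not determine the optimal rate of growth, and we prove no lower bound for general algorithms. The constant in $O(1.56^d)$ is absolute but very large, so the result does not improve the known bounds in small dimensions.

Several tools come from earlier work. Our lower bounds on $OPT$ are the dual feasible functions of Fekete and Schepers~\cite{FS}, which were applied to harmonic packing in~\cite{Cap}. Greedy balancing of an $\ell_p$ norm goes back to~\cite{AAG}, and sums and compositions of norms are treated in~\cite{NS,KMPS}. The random ordering in Lemma~\ref{optbin} is the correlation rounding argument of~\cite{BRS,RT}. Lemma~\ref{oneside} is in the spirit of the duality between entropy inequalities and H\"older-type inequalities~\cite{CC}.

Section~\ref{s:pre} collects preliminaries, and Section~\ref{s:alg} defines the algorithm. Section~\ref{s:w} introduces the weighting functions and proves the main theorem. The one-dimensional inequality is proved in Section~\ref{s:par}, and the lower bound for our algorithm in Section~\ref{s:ex}.

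\section{Preliminaries}\label{s:pre}
\subsection{Dual feasible functions and entropy}
A function $g:(0,1]\to[0,1]$ is \emph{dual feasible} if $\sum_j x_j\le1$ implies $\sum_j g(x_j)\le1$. The identity $\mathrm{id}$ is dual feasible. So is
\[
u_k(x)=\frac{\lceil (k+1)x\rceil-1}{k}\qquad(k=1,2,\dots),
\]
because the sum of the numerators is an integer smaller than $k+1$. Convex combinations of dual feasible functions are dual feasible.

\begin{lemma}[Fekete and Schepers~\cite{FS}]\label{dff}
Let $g_1,\dots,g_d$ be dual feasible. If a multiset $\mathcal B$ of items fits in one bin, then $\sum_{x\in\mathcal B}\prod_{i=1}^d g_i(x_i)\le1$.
\end{lemma}

We write $H$ for entropy and $\mathrm I$ for mutual information, with natural logarithms. We often use Gibbs' inequality: if $a\ge0$ and $\sum_v a(v)\le1$, then $H(V)\le\E\ln(1/a(V))$ for every random variable $V$ with finite support.

\subsection{Packing items into containers of one shape}
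For lengths $x,y$, let $\omega_y(x)=1/\lfloor y/x\rfloor$, which is infinite when $x>y$. For vectors $x,y$, let $\omega_y(x)=\prod_i\omega_{y_i}(x_i)$. The next lemma is a version of the harmonic algorithms of~\cite{CV,ES}.

\begin{lemma}\label{harm}
For every $y\in(0,1]^d$ there is an online algorithm Harmonic$(y)$ that packs items $x\le y$ into at most $\ee\sum_x\omega_y(x)+C_d$ containers of shape $y$, where $C_d=(2d)^d(2^d+1)$. The items in one container have total $\omega_y$-value at most $1$.
\end{lemma}
\begin{proof}
Scale the container to a unit cube. For a side $x_i$, let $n=\lfloor1/x_i\rfloor$, and let $j_i\ge0$ be the least integer for which $k_i=\lfloor n/2^{j_i}\rfloor<2d$. Round the side up to $1/(k_i2^{j_i})$. If $j_i=0$ then $k_i=n$, and otherwise $k_i\ge d$. Hence the volume of the rounded item lies between $\omega_y(x)$ and $(1+1/d)^d\omega_y(x)$.

Each of the fewer than $(2d)^d$ vectors $k$ has its own containers, which are divided into $\prod_i k_i$ equal cells. Say that a box has shape $j$ if its sides are $1/(k_i2^{j_i})$. The parent of $j\ne0$ is obtained by decreasing its last nonzero entry by one. To place an item of shape $j$, go through $j$, its parent, and so on, until a shape with a free box is found. If there is none, open a container and take one of its cells. Then halve the box repeatedly down to shape $j$, leaving one half free at each step.

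For each $k$ there is at most one free box of each shape $j\ne0$, and only the last container has free cells. The free volume is therefore at most $1+\sum_j2^{-(j_1+\dots+j_d)}=1+2^d$ for each $k$.
\end{proof}

\section{Algorithm Staged Harmonic (SH)}\label{s:alg}
Let $Z=\{\frac12+\frac j{6000}:1\le j\le1000\}$, so $\frac23\in Z$. A \emph{partition} is either $\{1\}$ or $\{z,1-z\}$ with $z\in Z$. Its elements are called \emph{parts}. There are $2001$ parts in total, and all are at least $\frac13$. Let $r=\lceil\sqrt d\rceil$ and $m=\lceil d/r\rceil$. The algorithm cuts bins in $m$ stages, treating $r$ coordinates in each stage.

\paragraph{The tree of cuts.}
All ways of doing this form a tree, in which \emph{box nodes} and \emph{cut nodes} alternate. A box node $v$ has a shape $y(v)$ and a set of treated coordinates. The root is the unit cube, and none of its coordinates is treated.

A box node with $k>0$ untreated coordinates has one child for each choice of a set $B$ of $\min\{r,k\}$ untreated coordinates and of a partition for each $i\in B$. This child is a cut node. It has one child for each choice of a part of each of these partitions. That child is a box node in which the coordinates of $B$ are treated and have the chosen parts as their lengths. Thus a cut node describes a division of its parent box into at most $2^r$ boxes.

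The leaves are the box nodes in which all coordinates are treated. Their number $n$ is at most $d!\cdot2001^d$. For a leaf $v$, let $\mathrm{path}(v)$ be the set of the $m$ box nodes, other than the root, on the path from the root to $v$.

\paragraph{Cutting on demand.}
Every leaf $v$ runs its own instance of Harmonic$(y(v))$, which requests a copy of $v$ whenever it needs a container. A request for the root is served by opening a bin. A request for another box node is served by an unused copy if there is one. Otherwise we request a copy of its grandparent and apply the cut of its parent, which produces one copy of every child of that cut. So the number of times a cut is applied is the maximum of the numbers of requests for its children. The number of requests for an inner box node is the total number of times its cuts are applied.

Given a vector $a\ge0$ indexed by the leaves, define $L_v(a)=a_v$ for a leaf, and
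\[
L_v=\sum_{q\text{ child of }v}L_q\quad\text{for an inner box node }v,\qquad
L_q=\Big(\sum_{v\text{ child of }q}L_v^{\,d}\Big)^{1/d}\quad\text{for a cut node }q.
\]
Let $L(a)$ be the value at the root, and let $S=L(1,\dots,1)$, so $1\le S\le n$. The function $L$ is monotone, homogeneous and subadditive. If $a$ counts the requests of the leaves, then at most $L(a)$ bins are open.

\paragraph{Choosing a leaf.}
The algorithm works in phases $j=0,1,\dots$. At the start of phase $j$ it sets $a_v=s_j:=2^jd^2$ for every leaf. The physical packing is not reset. An item $x$ is handled as follows.
\begin{enumerate}
\item For every cut node $q$ and child $v$ of $q$, compute $\pi(v)=(L_v(a)/L_q(a))^{d-1}$.
\item Choose a leaf $v$ that minimizes the \emph{price} $\omega_{y(v)}(x)\prod_{v'\in\mathrm{path}(v)}\pi(v')$.
\item Pass $x$ to the instance of Harmonic at $v$, and add $\omega_{y(v)}(x)$ to $a_v$.
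\item If $L(a)\ge2s_jS$, end the phase.
\end{enumerate}
The minimum price is finite, since some leaf has shape $(1,\dots,1)$.

\section{Weighting functions and results}\label{s:w}
The weighting functions are derived from the run of the algorithm, so we must bound a whole family of them.

\begin{definition}
A \emph{price system} $\nu$ assigns a positive number to every box node other than the root, so that the children of each cut node have total at most $1$. The weight of an item is
\[
w_\nu(x)=\min_{\text{leaves }v}\ \omega_{y(v)}(x)\prod_{v'\in\mathrm{path}(v)}\nu(v').
\]
Let $W$ be the supremum of $\sum_{x\in\mathcal B}w_\nu(x)$ over all price systems $\nu$ and all multisets $\mathcal B$ that fit in one bin.
\end{definition}

\begin{lemma}\label{cost}
$SH(I)\le\exp\big(O(\sqrt d\,\ln(2d))\big)\cdot W\cdot OPT(I)+C'_d$, where $C'_d$ depends only on $d$.
\end{lemma}
\begin{proof}
Consider a completed phase $j$. The derivative of $L$ with respect to $a_v$ is $\prod_{v'\in\mathrm{path}(v)}\pi(v')\le1$. An item raises the value of each node by at most $1$, and all values are at least $s_j\ge d^2$. So while its $\omega$-value is added, each factor $\pi(v')$ grows by a factor of at most $\ee^{1/d}$. The item therefore raises $L$ by at most $\ee$ times its price. As $L$ rises by at least $s_jS$ during the phase, the prices of its items sum to at least $s_jS/\ee$.

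Let $\bar\pi(v)$ be the largest value of $\pi(v)$ computed during the phase, and fix a cut node $q$. It has at most $2^d$ children, so H\"older's inequality shows that their $\pi$-values sum to at most $2$ at any moment. Whenever these values are computed, $1\le L_q/s_j<2n$. Group those moments by $\lfloor\log_{1+1/d}(L_q/s_j)\rfloor$. There are at most $1+2d\ln(2n)$ groups. Since $L_v$ does not decrease, $\pi(v)$ at any moment is at most $\ee$ times its value at the last moment of the same group. Hence
\[
\sum_{v\text{ child of }q}\bar\pi(v)\le\Lambda:=2\ee\,(1+2d\ln(2n))=O(d^3).
\]
Thus $\nu=\bar\pi/\Lambda$ is a price system. The price of every item $x$ of the phase is at most $\Lambda^mw_\nu(x)$. Summing over the bins of an optimal solution gives
\begin{equation}\label{phase}
s_jS\le\ee\,\Lambda^m\,W\cdot OPT(I).
\end{equation}

At the end of any phase $j$, completed or not, $L(a)\le2s_jS+1\le3s_jS$. Let $j^*$ be the last phase. Lemma~\ref{harm} and the properties of $L$ give
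\[
SH(I)\le\ee\sum_{j\le j^*}3s_jS+C_dS\le6\ee\,s_{j^*}S+C_dS.
\]
If $j^*=0$, this depends only on $d$. Otherwise apply~\eqref{phase} to phase $j^*-1$, and note that $m\le\sqrt d+1$.
\end{proof}

\subsection{Assigning one side to a part}
We use the dual feasible functions of $\mathcal G=\{\mathrm{id},u_1,u_2\}$, and the dual feasible function
\[
f=0.73\,\mathrm{id}+0.095\,u_1+0.05\,u_3+0.125\,u_5.
\]
For a side $x$, a part $y$ and $g\in\mathcal G$, let
\[
N(x)=\frac{\omega_1(x)^3}{f(x)^2},\qquad
\xi_y(x)=\frac{\lfloor y/x\rfloor}{\lfloor1/x\rfloor},\qquad
\rho_{y,g}(x)=\frac{\omega_y(x)}{g(x)^{1/3}f(x)^{2/3}}.
\]
Then $\rho_{y,g}^3=N/(\xi_y^3g)$, where division by zero gives $\infty$. All the numerical work is in the next lemma, which is proved in Section~\ref{s:par}.

\begin{lemma}\label{numeric}
Let $p$ be a nonnegative, nonzero function on $(0,1]$ with finite support. There are a partition $Q$ and functions $g_y\in\mathcal G$, $y\in Q$, such that
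\[
\sum_xp(x)N(x)\le3.79\,\Big(\sum_{y\in Q}M_y^{1/3}\Big)^3,\qquad\text{where }M_y=\sum_xp(x)\,\xi_y(x)^3g_y(x).
\]
\end{lemma}

For the analysis only, we round sides to a finite set. Let $\eps=10^{-4}$ and $\eta=\eps/4$. Fix a finite set $\Sigma\subset[\eta,1]$ that contains $\eta$, the positive multiples of $\frac1{12}$ up to $1$, and every number $y/k\ge\eta$ with $y$ a part and $k$ a positive integer. Add points so that consecutive elements have ratio at most $1+\eps$. The set $\Sigma$ does not depend on $d$. Let $\hat x$ be the least element of $\Sigma$ that is at least $x$. Then
\begin{equation}\label{round}
\rho_{y,g}(x)\le(1+\eps)\,\rho_{y,g}(\hat x).
\end{equation}
Indeed, if $x>\eta$, then each of $\omega_y,u_1,u_2,u_3,u_5$ has the same value at $x$ and at $\hat x$, and $\hat x\le(1+\eps)x$. If $x\le\eta$, the right side is infinite unless $g=\mathrm{id}$. In that case $\rho_{y,g}(x)=0.73^{-2/3}\omega_y(x)/x$, and $\omega_y(x)/x$ lies between $1/y$ and $1/(y-\eta)$.

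A \emph{rule} consists of a partition $Q$, functions $g_y\in\mathcal G$ for $y\in Q$, and a distribution $\mu$ of a pair $(X,Y)\in\Sigma\times Q$ under which $\rho_{Y,g_Y}(X)$ is finite. Its \emph{cost} is
\[
c(\mu)=\E\ln\rho_{Y,g_Y}(X)-H(Y)-\tfrac13H(X\mid Y).
\]

\begin{lemma}\label{oneside}
For every distribution $P$ on $\Sigma$ there is a finite mixture of rules under which $X$ has distribution $P$ and the following holds. If $K$ is the index of the rule, $A=(K,Y)$, and $g_A$ is the function that rule $K$ attaches to $Y$, then
\begin{equation}\label{single}
H(K)-\tfrac23H(A)-\tfrac13H(A\mid X)+\E\ln\rho_{Y,g_A}(X)\le\tfrac13\ln3.79.
\end{equation}
\end{lemma}
\begin{proof}
Since $H(A\mid X)=H(A)+H(X\mid A)-H(X)$, the left side is $\frac13H(P)$ plus the average cost of the rules. So we need a mixture with average cost at most $c_0=\frac13(\ln3.79-H(P))$.

The pairs (distribution of $X$, cost) of all rules form a compact set. Take its convex hull, and add all points obtained by increasing the cost. The resulting set is closed and convex. Suppose that it does not contain $(P,c_0)$. It does contain a point with first coordinate $P$, given by $Q=\{1\}$ and $g_1=\mathrm{id}$. Hence a strictly separating hyperplane is not vertical, and there is a function $\theta:\Sigma\to\mathbb R$ with
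\begin{equation}\label{sep}
c(\mu)-\E_\mu\theta(X)>c_0-\E_P\,\theta(X)\qquad\text{for every rule.}
\end{equation}
Put $p(x)=\ee^{3\theta(x)}/N(x)$ on $\Sigma$. Gibbs' inequality gives $H(P)+3\,\E_P\,\theta\le\ln\sum_xp(x)N(x)$. Take $Q$, $g_y$ and $M_y$ from Lemma~\ref{numeric}, and let $\Gamma=\sum_yM_y^{1/3}$. Then the right side of~\eqref{sep} is at least $-\ln\Gamma$.

Now define a rule, ignoring any part with $M_y=0$, by
\[
\mu(Y=y)=\frac{M_y^{1/3}}{\Gamma},\qquad
\mu(X=x\mid Y=y)=\frac{p(x)\,\xi_y(x)^3g_y(x)}{M_y}.
\]
For this rule,
\[
c(\mu)-\E_\mu\theta(X)=\E\ln\frac{M_Y^{1/3}}{\Gamma}
+\tfrac13\,\E\ln\frac{\mu(X\mid Y)\,\rho_{Y,g_Y}(X)^3}{p(X)N(X)}=-\ln\Gamma,
\]
because the last fraction equals $1/M_Y$. This contradicts~\eqref{sep}.
\end{proof}

\subsection{Upper bound on the asymptotic competitive ratio}
To bound the weights of the items of one bin, we send a random item to a random leaf. If the pieces that it visits are hard to predict, their prices are small on average. If they are easy to predict, they reveal little about the item, and Lemma~\ref{dff} can be applied with functions adapted to them.

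\begin{lemma}\label{optbin}
$W\le1.5594^d\,|\Sigma|^r$.
\end{lemma}
\begin{proof}
Fix a price system $\nu$ and a nonempty multiset $\mathcal B$ that fits in one bin. Let $w=w_\nu$, and let $w(\mathcal B)$ be the total weight. Draw an item $J$ of $\mathcal B$ with probability proportional to its weight, treating equal items as distinct. Then
\begin{equation}\label{total}
\ln w(\mathcal B)=H(J)+\E\ln w(J).
\end{equation}

\emph{A random leaf.}
Let $\sigma$ be a uniformly random ordering of the coordinates, independent of $J$. Let $X_t$ be the side of $J$ in coordinate $\sigma(t)$. Divide $\{1,\dots,d\}$ into consecutive blocks $B_1,\dots,B_m$, all of size $r$ except possibly the last. Fix one mixture from Lemma~\ref{oneside} for each distribution $P$.

We draw labels $A_t=(K_t,Y_t)$ one block at a time. Let $\F_s$ consist of $\sigma$ and the labels of the blocks before $B_s$. For $t\in B_s$, take the mixture for the conditional distribution of $\hat X_t$ given $\F_s$. Draw $A_t$ from the conditional distribution of $A$ given $X=\hat X_t$ in this mixture, using independent randomness for different $t$. Let $G_t\in\mathcal G$ be the function attached to $A_t$. By~\eqref{round}, $\rho_{Y_t,G_t}(X_t)$ is finite.

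The ordering and the labels define a path in the tree. In stage $s$ it treats the coordinates $\sigma(B_s)$, using the partitions of the rules $K_t$, and moves to the box node $v_s$ given by the parts $Y_t$. We write $K_{B_s}$, $Y_{B_s}$ and $A_{B_s}$ for the tuples of a block. The cut node of stage $s$ is determined by $\F_s$ and $K_{B_s}$, and its children have total $\nu$-value at most $1$. Gibbs' inequality gives $\E\ln\nu(v_s)\le-H(Y_{B_s}\mid K_{B_s},\F_s)$. Using this path in the definition of $w(J)$, we get
\begin{equation}\label{price}
\E\ln w(J)\le\sum_t\E\ln\omega_{Y_t}(X_t)+\sum_s\big(H(K_{B_s}\mid\F_s)-H(A_{B_s}\mid\F_s)\big).
\end{equation}

\emph{Two bounds on $H(J)$.}
Lemma~\ref{dff} with $f$ in every coordinate and Gibbs' inequality give
\begin{equation}\label{first}
H(J)\le\sum_t\E\ln\frac1{f(X_t)}.
\end{equation}
Once $\sigma$ and all labels are known, the functions $G_t$ are fixed. The same argument then gives $H(J\mid\sigma,A_1,\dots,A_d)\le\sum_t\E\ln(1/G_t(X_t))$. We add the information that the labels carry about $J$, computed block by block. Given $J$ and $\F_s$, the labels of $B_s$ are independent, and $A_t$ depends on $J$ only through $\hat X_t$. Hence
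\begin{equation}\label{second}
H(J)\le\sum_t\E\ln\frac1{G_t(X_t)}+\sum_s\Big(H(A_{B_s}\mid\F_s)-\sum_{t\in B_s}H(A_t\mid\hat X_t,\F_s)\Big).
\end{equation}
Substitute~\eqref{price}, two thirds of~\eqref{first} and one third of~\eqref{second} into~\eqref{total}:
\begin{equation}\label{combined}
\ln w(\mathcal B)\le\sum_s\Big(H(K_{B_s}\mid\F_s)-\tfrac23H(A_{B_s}\mid\F_s)-\tfrac13\sum_{t\in B_s}H(A_t\mid\hat X_t,\F_s)\Big)+\sum_t\E\ln\rho_{Y_t,G_t}(X_t).
\end{equation}

\emph{The labels of a block are nearly independent.}
For $0\le t<k\le d$, let $h_t=H(\hat X_k\mid\sigma,A_1,\dots,A_t)$. Given $\sigma$, the joint distribution of $J,A_1,\dots,A_t$ depends only on $\sigma(1),\dots,\sigma(t)$. Given these values, $\sigma(k)$ is uniform on the remaining coordinates. So $h_t$ does not depend on $k$. Setting $h_d=0$, we have $\ln|\Sigma|\ge h_0\ge h_1\ge\dots\ge h_d$.

Let $B_s=\{i+1,\dots,i'\}$ and $t\in B_s$. Given $\F_s$ and $\hat X_t$, the label $A_t$ is independent of the earlier labels of its block. By data processing,
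\[
\mathrm I(A_t;A_{i+1},\dots,A_{t-1}\mid\F_s)\le\mathrm I(\hat X_t;A_{i+1},\dots,A_{t-1}\mid\F_s)=h_i-h_{t-1}\le h_i-h_{i'}.
\]
Summing over $t$ and $s$, and using the chain rule, we obtain
\[
\sum_sH(A_{B_s}\mid\F_s)\ge\sum_s\sum_{t\in B_s}H(A_t\mid\F_s)-r\ln|\Sigma|.
\]

Insert this into~\eqref{combined}, together with~\eqref{round} and $H(K_{B_s}\mid\F_s)\le\sum_{t\in B_s}H(K_t\mid\F_s)$. The terms that belong to one index $t\in B_s$ now form the left side of~\eqref{single}, averaged over $\F_s$. Therefore
\[
\ln w(\mathcal B)\le\tfrac d3\ln3.79+d\ln(1+\eps)+r\ln|\Sigma|.
\]
Finally, $3.79^{1/3}<1.5592$ and $1.5592\,(1+\eps)<1.5594$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $d$, the asymptotic competitive ratio of Staged Harmonic for $d$-dimensional box packing is at most $C\cdot1.56^d$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{cost} and~\ref{optbin}, the ratio is at most $1.5594^d\exp\big(O(\sqrt d\,\ln(2d))\big)$.
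\end{proof}

\section{The parameters and the proof of Lemma~\ref{numeric}}\label{s:par}
Both sides of the inequality are homogeneous in $p$. Scale $p$ so that the maximum of $\sum_{y\in Q}M_y^{1/3}$, over all $Q$ and all choices of the $g_y$, is $1$. We must show that $\sum_xp(x)N(x)\le3.79$.

\paragraph{Constraints.}
Let $l$ and $t$ be the $p$-masses of $(\frac12,\frac23]$ and $(\frac13,\frac12]$. For $z\in Z$, let $l_z\le l$ and $t_z\le t$ be the $p$-masses of $(\frac12,z]$ and $(\frac13,1-z]$. Put
\[
\varphi(s)=(1-s^{1/3})^3\qquad(0\le s\le1).
\]
This function is convex and decreasing, and it is its own inverse.

The partition $\{1\}$, with $\mathrm{id}$, $u_1$ and $u_2$ in turn, gives
\begin{equation}\label{c1}
\sum_xp(x)\,x\le1,\qquad \sum_{x>2/3}p(x)\le1-l,\qquad l+t\le2.
\end{equation}
For $\{z,1-z\}$ with $g_z=u_1$ and $g_{1-z}=u_2$, we have $M_z=l_z$ and $M_{1-z}=t_z/16$. For $\{\frac23,\frac13\}$ we also use $g_{2/3}=u_1$ and $g_{1/3}=\mathrm{id}$. These choices give
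\begin{equation}\label{c2}
t_z\le16\,\varphi(l_z),\qquad\sum_{x\le1/3}p(x)\,\xi_{1/3}(x)^3x\le\varphi(l).
\end{equation}

\paragraph{Bounds on $N$.}
Table~\ref{t:N} follows from the definitions. In its lower half, $N(x)/x$ is decreasing on each interval $(\frac1{k+1},\frac1k]$, and the entry is a bound on its limit at the left endpoint.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|c|c|c|}
\hline
Interval & $f(x)$ & $N$ at left end & $N$ at right end\\\hline
$(2/3,1]$ & $\ge0.715$ & $1.957$ & --\\
$(1/2,2/3]$ & $0.73x+61/300$ & $3.096$ & $2.101$\\
$(1/3,1/2]$ & $0.73x+1/15$ & $1.301$ & $0.671$\\\hline\hline
$k=\lfloor1/x\rfloor$ & $f(x)$ & $N(x)/x$ & $\xi_{1/3}(x)=\lfloor k/3\rfloor/k$\\\hline
$3$ & $0.73x+1/24$ & $2.949$ & $1/3$\\
$4$ & $0.73x+1/40$ & $2.672$ & $1/4$\\
$5$ & $0.73x+1/40$ & $2.232$ & $1/5$\\
$6$ & $0.73x$ & $2.980$ & $1/3$\\
$7$ & $0.73x$ & $2.802$ & $2/7$\\
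$\ge8$ & $0.73x$ & $2.672$ & $\ge1/4$\\\hline
\end{tabular}
\caption{The function $f$, and upper bounds on $N$.}\label{t:N}
\end{table}

\begin{table}[ht]
\centering
\begin{tabular}{|c|cc|ccccc|}
\hline
Case & $\kappa$ & $\lambda$ & $a_0$ & $a_1$ & $a_2$ & $b_1$ & $b_2$\\\hline
1 & $2.98$ & $0$ & $0$ & $1.606$ & $0.115$ & $0.308$ & $-0.819$\\
2 & $2.4$ & $18$ & $0.357$ & $1.896$ & $0.501$ & $0.501$ & $-0.529$\\
3 & $1.35$ & $111$ & $1.057$ & $2.421$ & $1.201$ & $0.851$ & $-0.004$\\\hline
\end{tabular}
\caption{The parameters of the three cases.}\label{t:par}
\end{table}

Every row of Table~\ref{t:par} has the following properties, by Table~\ref{t:N}.
\begin{itemize}
\item For $x\le\frac13$ we have $N(x)\le(\kappa+\lambda\,\xi_{1/3}(x)^3)\,x$.
\item For $x>\frac23$ we have $N(x)-\kappa x\le a_0$.
\item On $(\frac12,\frac23]$, the function $N(x)-\kappa x$ is convex. It is at most $a_1$ at the left end and at most $a_2$ at the right end.
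\item On $(\frac13,\frac12]$, the same holds with $b_1$ and $b_2$.
\end{itemize}
We bound the last two functions by their chords. For $x\in(\frac12,\frac23]$, at least a fraction $6(\frac23-x)$ of the $z\in Z$ satisfy $x\le z$. For $x\in(\frac13,\frac12]$, at least a fraction $6(\frac12-x)-0.001$ satisfy $x\le1-z$. Also $a_1>a_2$, and $0<(b_1-b_2)\,t<3$ whenever $t>0$. With~\eqref{c1} and~\eqref{c2}, this gives
\begin{equation}\label{avg}
\sum_xp(x)N(x)\le0.003+\frac1{|Z|}\sum_{z\in Z}E(l_z,t_z),
\end{equation}
where
\[
E(u,v)=\kappa+\lambda\varphi(l)+a_0(1-l)+a_1u+a_2(l-u)+b_1v+b_2(t-v).
\]
It remains to choose a row, depending only on $(l,t)$, for which $E(u,v)\le3.781$ whenever $0\le u\le l$, $0\le v\le t$ and $v\le16\varphi(u)$. Note that $E$ is increasing in $u$ and in $v$.

\paragraph{Reduction to finitely many points.}
If $l\le0.134$, use the first row. Then $E\le2.98+1.606\,l+0.308\,(2-l)<3.77$. For $l>0.134$ we use
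\begin{itemize}
\item Case 1 if $l\le0.46$ or $t\ge(3l-1)/2$;
\item Case 2 if $0.46<l\le0.6$ and $t<(3l-1)/2$;
\item Case 3 if $l>0.6$ and $t<(3l-1)/2$.
\end{itemize}
Define
\begin{align*}
E_0(l)&=\kappa+a_0+(a_1-a_0)\,l+(\lambda+16b_1)\,\varphi(l),\\
E_1(l,t)&=\kappa+a_0+(a_1-a_0)\,l+(\lambda+16b_1-16b_2)\,\varphi(l)+b_2t,\\
E_2(l,t)&=\kappa+a_0+(a_2-a_0)\,l+\lambda\varphi(l)+(a_1-a_2)\,\varphi(t/16)+b_1t.
\end{align*}
All three functions are convex. On the curve $t=16\varphi(l)$, both $E_1$ and $E_2$ equal $E_0(l)$.

If $t\le16\varphi(l)$, then $E(u,v)\le E(l,t)\le E_0(l)$. In Case 1 this can happen only for $l\le0.46$, because $16\varphi(0.46)<0.19$.

If $t>16\varphi(l)$, let $u_0=\varphi(t/16)<l$. For $u\le u_0$ we have $E(u,v)\le E(u_0,t)=E_2(l,t)$. For $u_0\le u\le l$ we have $E(u,v)\le E(u,16\varphi(u))$. This bound is convex in $u$, and its values at $u_0$ and $l$ are $E_2(l,t)$ and $E_1(l,t)$. So $E(u,v)\le E^*(l,t):=\max\{E_1(l,t),E_2(l,t)\}$.

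Keep $l$ fixed, and move $t$ up and down until it reaches the curve or the boundary of its case. By convexity, $E^*$ is largest at one of the two ends. Apart from the curve, these ends lie on segments between the points
\[
P_1=(0.134,\,1.866),\qquad P_2=(0.46,\,0.19),\qquad P_3=(0.6,\,0.4),\qquad P_4=(1,1).
\]
The segments are $P_1P_4$ and $P_2P_4$ in Case 1, $P_2P_3$ in Case 2, and $P_3P_4$ in Case 3. By convexity again, it suffices to evaluate $E^*$ at the ends of these segments, and $E_0$ at the ends of the relevant range of $l$. Table~\ref{t:res} lists the results, computed from
\begin{gather*}
\varphi(0.134)<0.116413,\qquad\varphi(0.46)<0.011862,\qquad\varphi(0.6)<0.003839,\\
\varphi(\tfrac{1.866}{16})<0.13378,\qquad\varphi(\tfrac{0.19}{16})<0.45985,\qquad\varphi(\tfrac{0.4}{16})<0.35430,\qquad\varphi(\tfrac1{16})<0.21943.
\end{gather*}

\begin{table}[ht]
\centering
\begin{tabular}{|c|cccc|cccc|}
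\hline
Case & $E_0(0.134)$ & $E_0(0.46)$ & $E_0(0.6)$ & $E_0(1)$ & $E^*(P_1)$ & $E^*(P_2)$ & $E^*(P_3)$ & $E^*(P_4)$\\\hline
1 & $3.769$ & $3.778$ & & & $3.770$ & $3.778$ & & $3.767$\\
2 & & $3.774$ & $3.781$ & & & $3.774$ & $3.608$ & \\
3 & & & $3.704$ & $3.771$ & & & $3.703$ & $3.767$\\\hline
\end{tabular}
\caption{Upper bounds at the extreme points of each case.}\label{t:res}
\end{table}

No entry exceeds $3.781$. By~\eqref{avg}, $\sum_xp(x)N(x)\le3.784<3.79$, which proves Lemma~\ref{numeric}.\qed

\section{A bad example}\label{s:ex}
The algorithm cuts at finitely many positions, so it misses exact fits at all other positions. The following input exploits this. A similar obstacle for algorithms that round sizes independently of the input is discussed by Bansal and Khan~\cite{BK}.

\begin{proposition}
The asymptotic competitive ratio of Staged Harmonic is at least $1.5^d$.
\end{proposition}
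\begin{proof}
Fix $z\in(\frac12,\frac23)\setminus Z$. The input has $k$ copies of each of the $2^d$ items with sides in $\{z,1-z\}$, so $OPT=k$. Let $\gamma(z)=1$ and $\gamma(1-z)=\frac12$, and give an item the value $\prod_i\gamma(x_i)$. The total value is $1.5^dk$.

For a part $y$, let $\Gamma(y)=\max\{\lfloor y/z\rfloor,\frac12\lfloor y/(1-z)\rfloor\}$. By Lemma~\ref{harm}, a container of shape $(y_1,\dots,y_d)$ holds value at most $\prod_i\Gamma(y_i)$. We have $\Gamma(1)=1$. For $y\in Z$ with $y>z$ we have $\Gamma(y)=1$ and $\Gamma(1-y)=0$. For $y\in Z$ with $y<z$ we have $\Gamma(y)=\Gamma(1-y)=\frac12$. So $\Gamma$ sums to $1$ over every partition. By induction from the leaves, a copy of a box node holds value at most the product of $\Gamma(y_i)$ over its treated coordinates. In particular, every bin holds value at most $1$.
\end{proof}

Whether some online algorithm has ratio $1.5^{d+o(d)}$ for boxes remains open.

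\end{document}
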